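\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\renewcommand{\paragraph}[1]{\smallskip\noindent\textbf{#1}}

\newcommand{\vc}{\bm{c}}
\newcommand{\vd}{\bm{d}}
\newcommand{\vf}{\bm{f}}
\newcommand{\vg}{\bm{g}}
\newcommand{\vu}{\bm{u}}
\newcommand{\vw}{\bm{w}}
\newcommand{\vx}{\bm{x}}
\newcommand{\vl}{\bm{\ell}}
\newcommand{\vD}{\bm{\Delta}}
\newcommand{\rev}{\mathsf{rev}}
\newcommand{\del}{\mathsf{del}}
\newcommand{\ins}{\mathsf{ins}}
\newcommand{\Update}{\textsc{Update}}
\newcommand{\Step}{\textsc{Step}}
\newcommand{\Rebuild}{\textsc{Rebuild}}

\title{Deterministic Almost-Linear Time Minimum-Cost Flow\\ from Static Sparsifiers}
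\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the theorem of van den Brand, Chen, Kyng, Liu, Peng, Probst Gutenberg, Sachdeva and Sidford [FOCS '23] that exact minimum-cost flows can be computed deterministically in time $m^{1+o(1)}\log U\log C$.

As in earlier work, we cancel cycles that are found in a hierarchy of smaller and smaller graphs. Unlike earlier work, we never repair a level of the hierarchy. Each level is a static construction, and when an edge is deleted, everything that relied on it is handed to the next level. A deletion then causes many insertions but few deletions, while an insertion causes few insertions and no deletions. The large factor is therefore paid once, and not once per level. The proof uses no expanders, low-stretch trees, dynamic spanners or link-cut trees. It bounds the $m^{o(1)}$ factor by $\exp(O(\log^{3/4}m\log\log m))$.
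\end{abstract}

\section{Introduction}

An instance of \emph{minimum-cost flow} consists of a directed graph $G=(V,E)$ with $m$ edges, capacities $\vu^-\le\vu^+$ in $\mathbb Z^E$, costs $\vc\in\mathbb Z^E$ and demands $\vd\in\mathbb Z^V$. The task is to minimize $\vc^\top\vf$ over the flows that route $\vd$ and satisfy $\vu^-\le\vf\le\vu^+$. Maximum flow is a special case.

Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva \cite{CKL22} solved this problem in almost-linear time with a randomized algorithm. Van den Brand et al.\ \cite{BCK23} then removed the randomness, which gave the first deterministic improvement for capacitated maximum flow since Goldberg and Rao \cite{GR98}. Several simplifications have followed, but each rests on a substantial body of dynamic graph algorithms. In this paper we prove the deterministic theorem from scratch. We assume only textbook material: the algorithms of Dijkstra and Bellman--Ford, flow decomposition, and integrality of optimal flows.

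\paragraph{Paper Organization.}
The rest of the introduction reviews earlier proofs, states the result and credits the ideas we use. Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} is an overview. Section~\ref{sec:framework} reduces minimum-cost flow to a data structure problem, which Section~\ref{sec:chain} solves using a static spanner built in Section~\ref{sec:spanner}. The appendices prove two standard lemmas.

\subsection{Almost-Linear Time Flow Algorithms}

The known almost-linear time algorithms combine an outer optimization loop with a dynamic data structure. Most of the difficulty is in the data structure.

\paragraph{Min-Ratio Cycles.}
The structure of \cite{BCK23} maintains low-stretch forests and a spanner under vertex splits. The spanner needs deterministic expander decomposition and decremental shortest paths in expanders. The structure is correct only for updates that admit a hidden stable witness, and its analysis goes through a shift-and-rebuild game. Chen, Kyng, Liu, Meierhans and Probst Gutenberg \cite{CKL24} handle arbitrary updates by building a dynamic oblivious routing on top of the dynamic distance oracle of \cite{KMP24}. Recently Kyng, Meierhans, Probst Gutenberg and Sulser \cite{KMPS26} showed how to extract the cycles directly from that oracle. Their proof is the closest to ours. It still needs the dynamic vertex sparsifier of \cite{KMP24}, with its core graphs, and dynamic edge sparsification.

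\paragraph{Min-Ratio Cuts.}
Van den Brand et al.\ \cite{BCK24} work in the dual, where the steps are cuts. This gives a simpler algorithm than \cite{BCK23,CKL24}, built on a dynamic expander hierarchy for capacitated graphs. For maximum flow, Li and Wice \cite{LW26} replace the outer loop and keep this data structure.

\subsection{Our Results}

We reprove the main theorem of \cite{BCK23} in the following form.

\begin{theorem}[Min-cost flow]\label{thm:main}
Consider a minimum-cost flow instance with $m$ edges, whose demands and capacities are integers of absolute value at most $U$ and whose costs are integers of absolute value at most $C$, where $U,C\ge2$. A deterministic algorithm finds an optimal flow, or reports that the instance is infeasible, in time
\[
m\cdot\exp\bigl(O(\log^{3/4}m\,\log\log m)\bigr)\cdot\log U\log C\;=\;m^{1+o(1)}\log U\log C .
\]
\end{theorem}

In place of the exponent $3/4$, the deterministic algorithms of \cite{BCK23}, \cite{BCK24} and \cite{KMPS26} have $17/18$, $5/6$ and $20/21$. The randomized algorithm of \cite{BCK24} also has $3/4$. We treat only the static problem with linear costs, and not the further results of these papers on convex costs, dynamic flows and dynamic low-stretch trees.

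\subsection{Our Approach}

The hierarchies above have $d$ levels, each smaller than the previous one by a factor polynomial in some $k=m^{\Theta(1/d)}$. If one update to a level causes $R$ updates to the next, the total cost is about $R^d$, so $R$ must be $k^{o(1)}$. A single edge can be needed by $k$ or more others, so its deletion calls for a careful repair. These repairs account for much of the machinery.

We count insertions and deletions separately. In our hierarchy a deletion causes $\gamma=k^{o(1)}$ deletions and $K=m^{o(1)}$ insertions at the next level, where $K$ is much larger than $k$. An insertion causes $\gamma$ insertions and no deletions. Since
\begin{equation}\label{eq:matrix}
\begin{pmatrix}\gamma&0\\K&\gamma\end{pmatrix}^{d}=\begin{pmatrix}\gamma^d&0\\dK\gamma^{d-1}&\gamma^d\end{pmatrix},
\end{equation}
the factor $K$ does not compound. We can therefore respond to a deletion by passing the whole affected region to the next level, and all the graph theory takes place in a static lemma.

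\subsection{Additional Related Work}

\paragraph{The hierarchy.}
Solving flow problems by min-ratio cycles goes back to Wallacher and Zimmermann \cite{WZ92}. We take the overall design from \cite{CKL22}: stale lengths and gradients, alternating vertex and edge sparsification, and periodic rebuilding. Hierarchies of sparsifiers with growing terminal sets are studied in \cite{CGH20}. Insertions have been treated more cheaply than deletions before. The spanner of \cite{CKL24} absorbs many insertions, and the connectivity structure of Meierhans and Probst Gutenberg \cite{MP25} propagates only deletions and sends replacement edges to its last level. We have not seen \eqref{eq:matrix} used to make the sparsifiers static.

\paragraph{The sparsifiers.}
Our links between pivots are a variant of the paths of Andoni, Stein and Zhong \cite{ASZ20}, which descend from \cite{TZ05} and are used in \cite{KMP24}. Testing local neighborhoods for a good cycle, and otherwise projecting the cycle onto such paths, is the idea of \cite{KMPS26}. Testing the cycles formed by a spanner embedding is from \cite{CKL22}. Neighborhood covers are due to Awerbuch and Peleg \cite{AP90,ABCP98}, and Haeupler, Long and Saranurak \cite{HLS24} use them in dynamic vertex sparsifiers. Our shortcuts follow the pattern of a Fenwick tree \cite{Fen94}. The recursion in Section~\ref{sec:spanner} is modeled on algorithms for short cycle decomposition \cite{LSY19,PY19}.

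\paragraph{The outer loop.}
We use classical path following, with the function $z-\ln(1+z)$ from the theory of self-concordance \cite{Nes04} as a smoothed penalty. A growing cost multiplier also appears in \cite{SMKP26}, and a similar penalty appears on the dual side in \cite{LW26}. The rounding step is Cohen's \cite{Coh95}. The reduction to small capacities and costs is standard scaling \cite{EK72,GT90}, as in \cite[Lemma C.1]{CKL22}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs and flows.}
Graphs may have loops and parallel edges, and the input has no isolated vertices. Each edge has an orientation, but walks may traverse it either way. Paths and cycles are simple. We write $P\oplus Q$ for concatenation and $\rev(P)$ for reversal. A vector $\vf\in\mathbb R^E$ \emph{routes} $\vd$ if its net outflow at each vertex $v$ is $\vd_v$, and a \emph{circulation} routes $\bm 0$. Every circulation $\vD$ is a positive combination of \emph{conformal} cycles, which traverse each of their edges in the direction in which $\vD$ does. If $\vD$ is integral, it is a sum of such cycles.

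\paragraph{Lengths and gradients.}
Let the edges have lengths $\vl_e>0$ and gradients $\vg_e$. For a walk $P$, let $\vl(P)$ be the sum of its lengths and $\vg(P)$ the sum of its gradients, negated on edges traversed backwards. We write $\vl\circ\vD$ for the entrywise product.

\begin{definition}[Flat graph]
A graph is \emph{$\kappa$-flat} if $|\vg(Z)|\le\kappa\,\vl(Z)$ for every cycle $Z$.
\end{definition}

In a $\kappa$-flat graph the same inequality holds for every closed walk, and $|\vg^\top\vD|\le\kappa\|\vl\circ\vD\|_1$ for every circulation $\vD$. Give the two directions of each edge the weights $\kappa\vl_e\pm\vg_e$. Then Bellman--Ford finds either a cycle with $\vg(Z)<-\kappa\,\vl(Z)$, or potentials $\pi$ with
\begin{equation}\label{eq:potentials}
|\vg_e+\pi_v-\pi_w|\le\kappa\,\vl_e\qquad\text{for every edge }e=(v,w).
\end{equation}

\paragraph{Parameters.}
Logarithms are to base $2$, and we assume that $m$ exceeds a large constant. Throughout,
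\[
b=\lceil\log^{1/4}m\rceil,\qquad k=2^{b^2},\qquad\lambda=\lceil8\log(4m)\rceil+2 .
\]
Polylogarithmic factors are thus $b^{O(1)}$, and $b^{O(b)}=k^{o(1)}$.

\paragraph{Covers and blocks.}
The following lemma of \cite{AP90,ABCP98} is proved by ball growing in Appendix~\ref{app:cover}.

\begin{lemma}[Neighborhood cover]\label{lem:cover}
Let a graph have $N\le4m$ vertices, maximum degree at most $D$ and positive lengths, and let $r>0$. In time $DN\,b^{O(1)}$ we can find subtrees of the graph, each of diameter at most $\lambda r$, such that each vertex lies in at most $\lambda$ trees. For each vertex $v$ we also find one of these trees that contains all vertices within distance $r$ of $v$.
\end{lemma}

The \emph{tour} of a tree $T$ is a closed walk $v_0,v_1,\dots,v_{2|V(T)|-2}$ that traverses each edge twice. A vertex $v$ occurs on it at most $\deg(v)+1$ times. The tree path between $v_i$ and $v_j$ is contained in the part of the tour between positions $i$ and $j$.

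Given a \emph{block size} $s$, we cut the tour into \emph{blocks}, consisting of the positions $0,\dots,s-1$, then $s,\dots,2s-1$, and so on. Each vertex of $T$ is a \emph{member} of the block containing its first occurrence. We call $T$ \emph{light} if it has one block and \emph{heavy} otherwise. A heavy tree has at most $4|V(T)|/s$ blocks.

\paragraph{Computational Model.}
We use a word RAM whose words hold the input numbers and $O(\log m)$ further bits. Outside Appendix~\ref{app:scaling}, every stored number is a fixed-point number with $O(\log m)$ bits. Dictionaries are balanced search trees.

\section{Technical Overview}\label{sec:overview}

\paragraph{The Outer Loop.}
We replace the capacity constraints by a penalty and smooth it. The smoothed objective gives each edge a gradient and a length. If the graph is flat, the flow is close to optimal and we reduce the smoothing. Otherwise we push a small amount of flow around a cycle that violates flatness. After $m^{1+o(1)}$ pushes, and at most as many changes of a length or gradient, the flow can be rounded to an optimum.

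\paragraph{One Level.}
We fix a snapshot of the graph and cover it by trees at every distance scale. Each vertex gets a few \emph{shortcuts}, which lead it to the start of its block in each tree. The next level consists of the shortcuts of a small set of \emph{terminals}, together with any edges inserted since the snapshot.

A path that stays inside a light tree can be replaced by the shortcuts of its endpoints. Any other path lies in a heavy tree, so all its vertices are close to block starts of heavy trees. There are few of these \emph{pivots}, and the path can be replaced by a sequence of short \emph{links} between them. There are too many links to keep, so we keep a spanner of them.

Each replacement takes place inside a small subgraph, called a \emph{patch}. We test every patch once with Bellman--Ford. If the patch is flat, the replacement barely changes the gradient. If it is not, we have a cycle to push on. When an edge is deleted, we turn all vertices on or next to its patches into terminals. This inserts many shortcuts into the next level, but removes only the few that contain the deleted edge.

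\paragraph{Routing Flow.}
An edge of a deep level stands for a long walk in the input graph. It holds the flow pushed on it in a buffer, and passes it to the previous level only when the buffer is large. Each input edge lies on few such walks, so its flow is always known accurately enough.

\section{Flow Framework}\label{sec:framework}

This section reduces minimum-cost flow to the following data structure problem.

\begin{definition}\label{def:ds}
A \emph{cycle-canceling structure of quality $\alpha$} is given a graph with at most $m$ edges, lengths $\vl$, gradients $\vg$ and a step size $\theta>0$. All numbers given to it have $O(\log m)$ bits. It implicitly maintains a fixed-point circulation $\vx$, initially $\bm0$. It explicitly maintains a vector $\widetilde{\vx}$ that satisfies $\vl_e|\vx_e-\widetilde{\vx}_e|\le\alpha\theta$ for all $e$ after every operation. The operations are:
\begin{itemize}
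\item $\Update(e)$: make $\widetilde{\vx}_e$ equal to $\vx_e$ and report it, then accept new values of $\vl_e$ and $\vg_e$.
\item $\Step()$: either report correctly that the graph is $\alpha$-flat, or add to $\vx$ a circulation $\vD$ with $\|\vl\circ\vD\|_1\le\theta$ and $\vg^\top\vD\le-\theta/2$.
\end{itemize}
Initialization and any $q\le m^{O(1)}$ operations take total time $\alpha(m+q)$. This includes listing all changes to $\widetilde{\vx}$.
\end{definition}

\begin{theorem}\label{thm:framework}
Suppose there is a deterministic cycle-canceling structure of quality $\alpha\le m^{O(1)}$, where $\alpha$ is a power of two. Then instances with $U,C\le m^{O(1)}$ can be solved deterministically in time $O(\alpha^4m\log^2m)$.
\end{theorem}

\subsection{The Penalty and Its Smoothing}

Ignoring capacities, route $\vd$ along a spanning forest. If this is impossible, the instance is infeasible. From now on, a \emph{flow} is any vector that routes $\vd$. Let $M=2mC$ and
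\[
F(\vf)=\vc^\top\vf+M\sum_{e,\pm}|\vf_e-\vu_e^\pm| ,
\]
where the sum has two terms for each edge. Since $F\ge-2mMU$, some integral flow $\vf^*$ minimizes $F$ among integral flows. Put $F^*=F(\vf^*)$. Comparing with the forest flow gives $|F^*|\le m^{O(1)}$.

\begin{lemma}[Penalty and rounding]\label{lem:penalty}
\leavevmode
\begin{enumerate}
\item If the instance is feasible, every integral flow with $F(\vf)=F^*$ is a minimum-cost flow.
\item Given a flow $\vf$ whose entries are multiples of $2^{-j}$, we can find an integral flow $\vf'$ with $F(\vf')\le F(\vf)$ in time $O(mj)$. In particular, $F(\vf)\ge F^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The penalty of an edge is a constant plus $2M$ times the distance from $\vf_e$ to $[\vu_e^-,\vu_e^+]$. So it suffices to show that $\vf$ is feasible. Suppose it violates a capacity of $e$, and let $\vf'$ be a feasible integral flow. Push one unit around a conformal cycle of $\vf'-\vf$ through $e$. No penalty grows, that of $e$ drops by $2M$, and the cost grows by at most $mC$. This contradicts minimality.

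(2) Let $j\ge1$. The edges on which $2^j\vf_e$ is odd have even degree at every vertex, so they split into edge-disjoint cycles. The function $F$ is affine between the two flows obtained by pushing $\pm2^{-j}$ around such a cycle, because its breakpoints are integers. Push around each cycle in a direction that does not increase $F$, and continue with $j-1$.
\end{proof}

We smooth $|z|$ to $h(z)=|z|-\ln(1+|z|)$, which has $h'(z)=z/(1+|z|)$ and $h''(z)=(1+|z|)^{-2}$. For a parameter $t>0$, define
\[
\phi_e(y)=t\vc_ey+\sum_\pm h\bigl(tM(y-\vu_e^\pm)\bigr),\qquad
w_e(y)=\sum_\pm\frac1{\frac1{tM}+|y-\vu_e^\pm|},\qquad
\Phi(\vf)=\sum_e\phi_e(\vf_e)-tF^* .
\]
Then $0\le\phi_e''\le w_e^2$. If $w_e(\bar y)|y-\bar y|\le1/2$, each denominator in $w_e$ changes by at most half its value as we move from $\bar y$ to $y$. In this case
\begin{equation}\label{eq:stable}
\tfrac12w_e(\bar y)\le w_e(y)\le2w_e(\bar y)\qquad\text{and}\qquad|\phi_e'(y)-\phi_e'(\bar y)|\le4w_e(\bar y)^2|y-\bar y| .
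\end{equation}

\begin{lemma}[Flatness bounds the gap]\label{lem:gap}
Let $\vf$ be a flow. If $G$ is $1$-flat for the gradients $\phi'_e(\vf_e)$ and the lengths $w_e(\vf_e)$, then $t(F(\vf)-F^*)\le4m$.
\end{lemma}
\begin{proof}
For all reals $z$ and $z^*$, the bound $h'(z)z^*\le|z||z^*|/(1+|z|)$ gives
\[
|z^*|-|z|-h'(z)(z^*-z)\;\ge\;\frac{|z^*|-|z|}{1+|z|}\;\ge\;\frac{|z^*-z|}{1+|z|}-2 .
\]
Sum this over the $2m$ pairs $z=tM(\vf_e-\vu_e^\pm)$ and $z^*=tM(\vf^*_e-\vu_e^\pm)$. With $\vD=\vf^*-\vf$ we get
\[
t(F^*-F(\vf))\ge\sum_e\phi_e'(\vf_e)\vD_e+\sum_ew_e(\vf_e)|\vD_e|-4m .
\]
As $\vD$ is a circulation, flatness says that the two sums have a nonnegative total.
\end{proof}

\subsection{The Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:framework}]
The algorithm runs in phases. A phase starts with $t(F(\vf)-F^*)\le8m$ and ends with $t(F(\vf)-F^*)\le4m$, after which we double $t$. We begin with the forest flow and a small enough power of two $t=m^{-O(1)}$. After $O(\log m)$ phases, a phase with $t>4m$ ends with $F(\vf)<F^*+1$. Since $F$ is an integer on integral flows, Lemma~\ref{lem:penalty} then yields an optimal flow. If this flow violates a capacity, the instance is infeasible.

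\paragraph{One phase.}
Let $\vf^0$ be the flow at the start of the phase. We initialize a new structure with $\theta=2^{-13}\alpha^{-3}$, and write $\vf=\vf^0+\vx$ and $\widetilde{\vf}=\vf^0+\widetilde{\vx}$. Let $\bar{\vf}_e$ be the value of $\vf_e$ when $e$ was last updated, initially $\vf^0_e$, and let $\bar{\vw}_e=w_e(\bar{\vf}_e)$. The structure is given the length $\vl_e$ and gradient $\vg_e$ defined by
\[
\vl_e\text{ is the power of two in }\Bigl(\frac{\bar{\vw}_e}{8\alpha},\frac{\bar{\vw}_e}{4\alpha}\Bigr],\qquad
\vg_e\text{ is a multiple of }\frac{\vl_e}8\text{ nearest to }\phi_e'(\bar{\vf}_e).
\]
Repeat the following until $\Step$ reports that the graph is flat:
\begin{enumerate}
\item Call $\Step()$.
\item While some edge has $\vl_e|\widetilde{\vf}_e-\bar{\vf}_e|>2\alpha\theta$, call $\Update(e)$ and recompute $\bar{\vf}_e$, $\vl_e$ and $\vg_e$.
\end{enumerate}
Only edges on which $\widetilde{\vx}$ has changed need to be examined in the second line. At the end, read off $\vf$ by updating every edge.

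\paragraph{Correctness.}
Before each step, $\vl_e|\vf_e-\bar{\vf}_e|\le3\alpha\theta$. So every point $\vf'$ on the segment from $\vf$ to $\vf+\vD$ has $\vl_e|\vf'_e-\bar{\vf}_e|\le4\alpha\theta$, and hence $\bar{\vw}_e|\vf'_e-\bar{\vf}_e|\le32\alpha^2\theta\le1/2$. By \eqref{eq:stable},
\begin{equation}\label{eq:graderr}
|\phi_e'(\vf'_e)-\vg_e|\le4\cdot8\alpha\vl_e\cdot32\alpha^2\theta+\vl_e/8=\vl_e/4 .
\end{equation}
Thus each successful step changes $\Phi$ by at most $\vg^\top\vD+\|\vl\circ\vD\|_1/4\le-\theta/4$. When $\Step$ reports flatness, \eqref{eq:graderr} and \eqref{eq:stable} show that every cycle $Z$ has true gradient at most
\[
2\alpha\,\vl(Z)\le\tfrac12\bar{\vw}(Z)\le\sum_{e\in Z}w_e(\vf_e)
\]
in absolute value. Lemma~\ref{lem:gap} then gives $t(F(\vf)-F^*)\le4m$.

\paragraph{Running time.}
We have
\begin{equation}\label{eq:phi}
\Phi(\vf)=t(F(\vf)-F^*)-\sum_{e,\pm}\ln\bigl(1+tM|\vf_e-\vu_e^\pm|\bigr),
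\end{equation}
so $\Phi\le8m$ at the start of the phase, and therefore throughout it. From $h(z)\ge|z|/2-1$ we also get
\[
\Phi(\vf)\ge t\bigl((M-C)\|\vf\|_1-mMU-F^*\bigr)-2m .
\]
Hence every iterate has $\|\vf\|_1\le m^{O(1)}$, and all lengths and gradients have $O(\log m)$ bits. By \eqref{eq:phi} and Lemma~\ref{lem:penalty}(2), $\Phi\ge-O(m\log m)$. So the phase has $O(\alpha^3m\log m)$ steps.

An edge updated in the loop has $\vl_e|\vf_e-\bar{\vf}_e|>\alpha\theta\ge\theta$, and each step contributes at most $\theta$ in total to these quantities. So the loop makes no more updates than steps. The phase takes time $O(\alpha^4m\log m)$.
\end{proof}

\section{Data Structure Chain}\label{sec:chain}

In this section we build the data structure.

\begin{theorem}\label{thm:ds}
There is a deterministic cycle-canceling structure of quality $\alpha=b^{O(b^3)}$.
\end{theorem}

Since $b^{O(b^3)}=\exp(O(\log^{3/4}m\log\log m))$, Theorems~\ref{thm:framework} and~\ref{thm:ds} prove Theorem~\ref{thm:main} for $U,C\le m^{O(1)}$. Lemma~\ref{lem:scaling} extends it to all $U$ and $C$.

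Multiplying $\vl$, $\vg$ and $\theta$ by a common power of two, we assume that the lengths are positive integers. Section~\ref{sec:static} constructs one level, Section~\ref{sec:dynamic} maintains a chain of levels, and Section~\ref{sec:routing} routes flow in the chain.

\subsection{A Static Vertex Sparsifier}\label{sec:static}

\begin{lemma}[Sparsifier]\label{lem:static}
There are $\gamma=b^{O(b)}$ and $K=2^{O(b^3)}$, with $K\ge k$, for which the following holds. Let $S$ be a simple graph with $N\le4m$ vertices, maximum degree at most $3$, and integer lengths in $[1,m^{O(1)}]$. In time $KN$ we can compute:
\begin{enumerate}
\item a collection of paths in $S$, called \emph{shortcuts}, such that each has at most $k$ edges and each edge lies on at most $\gamma$ of them;
\item for each vertex $v$, a set $H(v)$ of at most $\gamma$ shortcuts;
\item a set $A$ of at most $\gamma N/k$ vertices;
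\item a collection of at most $KN$ subgraphs of $S$, called \emph{patches}, such that each has at most $K$ vertices and each edge lies in at most $K$ of them.
\end{enumerate}
These objects have the following property, for any gradients. Let $S^+$ arise from $S$ by deleting some edges and inserting \emph{new} edges, possibly at new vertices $v$, for which $H(v)=\emptyset$. Call a shortcut or patch \emph{damaged} if it contains a deleted edge, and \emph{intact} otherwise.

Let $X$ be any set of \emph{terminals} that contains $A$, the endpoints of the new edges, and every vertex that lies on a damaged patch or is adjacent in $S$ to such a vertex. Let $S'$ consist of the new edges and one edge for each intact shortcut in $\bigcup_{v\in X}H(v)$, with the endpoints, length and gradient of that shortcut.

If $S'$ and all intact patches are $\kappa$-flat, then $S^+$ is $\gamma\kappa$-flat.
\end{lemma}

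The construction uses a static spanner, which we build in Section~\ref{sec:spanner}. A walk with $q$ edges makes $q+1$ \emph{visits} to vertices.

\begin{lemma}[Spanner]\label{lem:spanner}
There are $L=b^{O(b)}$ and $K'=2^{O(b^3)}$ for which the following holds. Let $J$ be a multigraph with $N\le4m$ vertices and maximum degree at most $k^3$. In time $K'|E(J)|$ we can find a set $E'$ of at most $LN$ edges, and for each edge $e$ of $J$ a walk $\Pi(e)$ in $E'$ that joins the endpoints of $e$ and has at most $L$ edges. Together these walks visit each vertex at most $K'$ times.
\end{lemma}

\paragraph{Trees.}
The \emph{scales} are $r=1,2,4,\dots$, up to the first that is at least the total length of $S$. For a path or cycle $P$ with at least one edge, let $r(P)$ be the least scale that is at least $\vl(P)$, so that $r(P)<2\vl(P)$. For each scale $r$, take the trees of Lemma~\ref{lem:cover}. Also regard each edge $e$ as a one-edge tree of scale $r(e)$. Fix $\omega=O(\log^2m)$ that bounds both the number of scales and the number of trees containing any vertex. Cut all tours into blocks of size $k$, and call the first vertex of a block its \emph{hub}.

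\paragraph{Shortcuts.}
Let $T$ be a tree of scale $r$ with tour $v_0,v_1,\dots$. For each position $j$ not divisible by $k$, let $j^-$ be $j$ with its lowest nonzero bit cleared. The tree path from $v_j$ to $v_{j^-}$ is a shortcut, unless it is empty.

Starting at the first occurrence of a vertex $v$ and following $j\mapsto j^-$ leads to the hub of its block. We call this walk the \emph{spoke} $\sigma_T(v)$. It stays inside the block, has fewer than $k$ edges, and consists of at most $\log k$ shortcuts. Its length is therefore at most $\mu r$, where $\mu=\lambda\log k$. Let $H(v)$ be the set of shortcuts on all spokes of $v$. Because of the one-edge trees, every edge $(v,w)$ of $S$ is itself a shortcut in $H(v)\cup H(w)$.

\paragraph{Links.}
Let $\rho(v)$ be the least scale of a heavy tree containing $v$, or $\infty$ if there is none. If $\rho(v)<\infty$, fix such a tree and let $\sigma(v)$ be the spoke of $v$ in it. This spoke ends at a hub, the \emph{pivot} of $v$. For a light tree $T$ and vertices $x,y\in V(T)$, define the walks
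\[
R_T(x,y)=\sigma_T(x)\oplus\rev(\sigma_T(y)),\qquad
\Lambda_T(x,y)=\rev(\sigma(x))\oplus R_T(x,y)\oplus\sigma(y).
\]
The first leads from $x$ to $y$. The second is defined when $\rho(x),\rho(y)<\infty$, and leads from the pivot of $x$ to the pivot of $y$. We call it a \emph{link} with \emph{anchors} $x$ and $y$. Its scale $r$ is the largest of $\rho(x)$, $\rho(y)$ and the scale of $T$, so its length is at most $4\mu r$.

\paragraph{Initial terminals and patches.}
For each scale $r$, let $J_r$ be the multigraph on the pivots whose edges are the links of scale $r$. A vertex anchors at most $2\omega k$ links. It is the hub of at most $4\omega$ blocks, each with at most $k$ members. So $J_r$ has maximum degree at most $8\omega^2k^2\le k^3$, and we may apply Lemma~\ref{lem:spanner} to it. Let $A$ be the set of anchors of the links kept in these spanners. The patches are:
\begin{enumerate}
\item[(a)] for each light tree $T$, the induced subgraph $S[V(T)]$;
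\item[(b)] for each link $\Lambda$, the union of $\Lambda$ and the links on its walk $\Pi(\Lambda)$.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:static}]
We first check the four bounds. For a fixed value of $j-j^-$, the tour segments from $j^-$ to $j$ are disjoint. So each edge lies on at most $2\omega\log k$ shortcuts. Clearly $|H(v)|\le\omega\log k$. There are at most $4\omega N/k$ pivots, so $|A|\le8\omega^2LN/k$.

There are at most $\omega(k+1)N$ patches, each with at most $4k(L+1)$ vertices. An edge lies inside at most $2\omega$ blocks, and any link through it is anchored at a member of one of them. So the edge lies on at most $4\omega^2k^2\le k^3$ links. Each link is used by at most $K'$ of the walks $\Pi(\cdot)$. Hence the edge lies in at most $\omega+k^3(K'+1)$ patches. The time bound follows from these counts and Lemmas~\ref{lem:cover} and~\ref{lem:spanner}.

We turn to flatness. Take potentials $\pi$ for $S'$ as in \eqref{eq:potentials}, extend them by zero, and add $\pi_v-\pi_w$ to the gradient of every edge $(v,w)$. This does not change the gradient of any closed walk. So we may assume that
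\begin{equation}\label{eq:gauge}
|\vg(W)|\le\kappa\,\vl(W)\qquad\text{for every walk $W$ in $S'$.}
\end{equation}
In particular, this holds for a spoke of a terminal if the spoke has no deleted edge. Call a vertex \emph{safe} if it lies on no damaged patch.

\begin{claim}\label{clm:path}
Let $P$ be a cycle of $S$, or a path of $S$ between two terminals. If all vertices of $P$ are safe, then $|\vg(P)|\le81\mu L\kappa\,\vl(P)$.
\end{claim}

The claim implies the lemma. Cut a cycle of $S^+$ at its terminals, leaving it whole if it has none. A piece with one edge has terminal endpoints, so it is an edge of $S'$ and \eqref{eq:gauge} applies. A longer piece lies in $S$, and each of its vertices is a non-terminal or adjacent to one. These vertices are safe, so the claim applies. Summing over the pieces shows that $S^+$ is $81\mu L\kappa$-flat, and $81\mu L=b^{O(b)}$.

It remains to prove the claim. Call a path or cycle $Q$ \emph{small} if its vertices lie in a light tree of scale $r(Q)$. Single edges are small. We use three facts.

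\begin{enumerate}
\item[(i)] \emph{If $Q$ is not small, then $\rho(v)\le r(Q)$ for every vertex $v$ of $Q$.} Indeed, some tree of scale $r(Q)$ contains the ball of radius $r(Q)$ around the start of $Q$. This tree contains all vertices of $Q$, so it is heavy.

\item[(ii)] \emph{If $Q$ is small with tree $T$ and leads from a safe vertex $x$ to $y$, then}
\[
|\vg(Q)-\vg(R_T(x,y))|\le\kappa\bigl(\vl(Q)+2\mu r(Q)\bigr)\le5\mu\kappa\,\vl(Q).
\]
Indeed, $Q\oplus\rev(R_T(x,y))$ is a closed walk in the patch $S[V(T)]$. This patch contains $x$, so it is intact and hence $\kappa$-flat.

\item[(iii)] \emph{A link $\Lambda$ of scale $r$ with a safe anchor has no deleted edge, and $|\vg(\Lambda)|\le12\mu L\kappa r$.} Indeed, its patch is intact. The walk $W=\Pi(\Lambda)$ has length at most $4\mu Lr$. It consists of spokes of vertices in $A$, so it is a walk in $S'$. Flatness of the patch and \eqref{eq:gauge} give $|\vg(\Lambda)|\le\kappa(\vl(\Lambda)+\vl(W))+\kappa\,\vl(W)$.
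\end{enumerate}

Suppose first that $P$ is small, with tree $T$, and leads from $x$ to $y$. If $x=y$, then $\vg(R_T(x,y))=0$. Otherwise $x$ and $y$ are terminals and $S[V(T)]$ is intact, so \eqref{eq:gauge} gives $|\vg(R_T(x,y))|\le4\mu\kappa\,\vl(P)$. In both cases (ii) proves the claim.

Now suppose that $P$ is not small. Remove its shortest prefix that is not small, and repeat until the remainder is small or empty. Each removed segment is a small path followed by one edge. We have thus split $P$ into small paths $Q_1,\dots,Q_q$, with two from each segment and possibly the remainder.

Let $Q_j$ lead from $x_{j-1}$ to $x_j$ and have the tree $T_j$. By (i), the link $\Lambda_j=\Lambda_{T_j}(x_{j-1},x_j)$ exists. Its scale is at most $r(P')$ if $Q_j$ comes from the segment $P'$, and at most $r(P)$ if $Q_j$ is the remainder. So the scales of these links sum to at most $6\vl(P)$. The pivot spokes of consecutive links cancel, which gives
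\[
\vg(P)=\sum_{j}\bigl(\vg(Q_j)-\vg(R_{T_j}(x_{j-1},x_j))\bigr)+\sum_j\vg(\Lambda_j)+\bigl(\vg(\sigma(x_0))-\vg(\sigma(x_q))\bigr).
\]
In absolute value, the first sum is at most $5\mu\kappa\,\vl(P)$ by (ii), and the second is at most $72\mu L\kappa\,\vl(P)$ by (iii). The last term vanishes if $P$ is a cycle. Otherwise $x_0$ and $x_q$ are terminals. Their pivot spokes lie on $\Lambda_1$ and $\Lambda_q$, so they have no deleted edge, and by (i) each has length at most $\mu r(P)$. By \eqref{eq:gauge}, the last term is at most $4\mu\kappa\,\vl(P)$. This proves the claim.
\end{proof}

\subsection{Maintaining the Chain}\label{sec:dynamic}

Let $m_i=mk^{-i/2}$, and let $d=O(b^2)$ be the least index with $m_d<1$. We maintain graphs $G_0,\dots,G_d$, where $G_0$ is the input graph and $G_i$ has at most $m_i$ edges. In particular, $G_d$ has no edges. We treat $\Update(e)$ as a deletion followed by an insertion, so an edge keeps its length and gradient for as long as it exists.

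\paragraph{Building a level.}
To build level $i<d$, we form a \emph{snapshot} $S_i$ of $G_i$. Drop the isolated vertices, and replace each other vertex $v$ by a balanced binary tree with root $v$ and one leaf for each edge end at $v$. The edges of these binary trees are \emph{auxiliary}, and have length $1$ and gradient $0$. Then $S_i$ is simple, has maximum degree at most $3$, and has at most $4m_i$ vertices.

Apply Lemma~\ref{lem:static} to $S_i$. Run Bellman--Ford on each patch, and if the patch is not $1$-flat, \emph{store} a cycle $Z$ of it with $\vg(Z)<-\vl(Z)$. Let $S_i^+$ denote $S_i$ with all later updates to $G_i$ applied, where new edges are attached to the roots. We keep a terminal set $X_i$, initially $A$, and let $G_{i+1}$ be the graph $S'$ of Lemma~\ref{lem:static}. Initially
\[
|E(G_{i+1})|\le4\gamma^2m_i/k\le m_{i+1}/2 .
\]
Lengths and gradients grow by a factor of at most $k$ per level. As $k^d=m^{O(1)}$, the lemma applies at all levels with the same $\gamma$ and $K$. The procedure $\Rebuild(i)$ discards $G_{i+1},\dots,G_d$ and builds levels $i,\dots,d-1$ in order. We initialize with $\Rebuild(0)$.

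\paragraph{Traces.}
Dropping the auxiliary edges from a walk in $S_i^+$ gives a walk in $G_i$, called its \emph{trace}. The trace has the same gradient and no larger length. In particular, each edge of $G_{i+1}$ has a trace with at most $k$ edges, and each edge of $G_i$ occurs at most $\gamma$ times in these traces. Replacing edges by their traces turns a closed walk in $G_{i+1}$ into a closed walk in $G_i$.

\paragraph{Updates.}
After an edge of $G_0$ is deleted or inserted, we make two passes over $i=0,\dots,d-1$.
\begin{enumerate}
\item Delete each edge of $G_{i+1}$ whose trace contains an edge just deleted from $G_i$. Discard the stored cycles of the patches of $S_i$ that have become damaged.
\item Add to $X_i$ the vertices that Lemma~\ref{lem:static} now requires. Insert into $G_{i+1}$ the edges just inserted into $G_i$, and those intact shortcuts of the new terminals that are not yet present. If $G_{i+1}$ now has more than $m_{i+1}$ edges, call $\Rebuild(i)$ and end the pass.
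\end{enumerate}
Afterwards each $G_{i+1}$ is again the graph $S'$ determined by $S_i^+$ and $X_i$.

\begin{lemma}[Quality]\label{lem:quality}
If no cycle is stored at any level, then $G_0$ is $(\lambda\gamma)^d$-flat.
\end{lemma}
\begin{proof}
All intact patches are $1$-flat, and so is the empty graph $G_d$. Suppose that $G_{i+1}$ is $\kappa$-flat for some $\kappa\ge1$. By Lemma~\ref{lem:static}, $S_i^+$ is $\gamma\kappa$-flat. Each edge of $G_i$ corresponds to a walk between roots in $S_i^+$, which has the same gradient and at most $2\lceil\log 2m\rceil\le\lambda-1$ auxiliary edges. This walk is at most $\lambda$ times as long as the edge. So $G_i$ is $\lambda\gamma\kappa$-flat, and the lemma follows by induction.
\end{proof}

\begin{lemma}[Update time]\label{lem:time}
Initialization and $q$ deletions and insertions in $G_0$ take total time $K^{O(1)}(3\gamma)^d(m+q)$.
\end{lemma}
\begin{proof}
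Let $\del_i$ and $\ins_i$ be the total numbers of deletions and insertions that the passes make in $G_i$. Edges discarded or created by $\Rebuild$ are not counted, since they are not propagated.

A deletion in $G_i$ causes at most $\gamma$ deletions in $G_{i+1}$. It also damages at most $K$ patches, and so creates at most $4K^2$ terminals. An insertion causes no deletion and creates at most two terminals. Each new terminal causes at most $\gamma$ insertions. Therefore
\[
\del_{i+1}\le\gamma\,\del_i,\qquad\ins_{i+1}\le3\gamma\,\ins_i+4\gamma K^2\,\del_i .
\]
By induction, $\del_i\le\gamma^iq$ and $\ins_i\le(3\gamma)^i(1+2iK^2)q$. Each of these changes is processed in time $K^{O(1)}$, using lists of the shortcuts and patches that contain each edge.

The building in $\Rebuild(i)$ takes time $K^{O(1)}m_i$, and discarding an edge is charged to its creation. When the second pass calls $\Rebuild(i)$, more than $m_{i+1}/2=m_i/(2\sqrt k)$ edges have been inserted into $G_{i+1}$ since it was last built. We charge $K^{O(1)}$ to each of them.
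\end{proof}

\subsection{Routing Flow}\label{sec:routing}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
Every edge $e$ of every $G_i$ has a \emph{buffer} $y_e$, initially zero. The buffers of $G_0$ form the vector $\widetilde{\vx}$, and they keep their values through $\Update$. To \emph{flush} an edge $e$ of $G_i$ with $i\ge1$, we send $y_e$ units along its trace and set $y_e=0$. Here sending means adding the amount, with the appropriate sign, to the buffer of each edge on the trace. Define $\vx$ as the value that $\widetilde{\vx}$ would take if we flushed all edges, deepest level first. Flushing does not change $\vx$.

We flush in two situations. Edges that are about to be deleted or discarded are flushed, deepest level first. At the end of each operation, we flush edges of $G_1,\dots,G_d$ with $\vl_e|y_e|>\theta$ until there are none. We call a flush of the second kind an \emph{overflow}.

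\paragraph{Steps.}
If no cycle is stored, $\Step$ reports flatness, which is correct by Lemma~\ref{lem:quality} for $\alpha\ge(\lambda\gamma)^d$. Otherwise it takes a stored cycle $Z$, say in $S_i$. It picks the power of two $\delta$ with $\theta/2<\delta\,\vl(Z)\le\theta$, and sends $\delta$ units along the trace of $Z$ in $G_i$. This adds to $\vx$ a flow $\vD$ of $\delta$ units around a closed walk in $G_0$, whose gradient is $\vg(Z)$ and whose length is at most $\vl(Z)$. Hence
\[
\|\vl\circ\vD\|_1\le\theta\qquad\text{and}\qquad\vg^\top\vD=\delta\,\vg(Z)<-\theta/2 .
\]
Since $m^{-O(1)}\le\delta\le m^{O(1)}$, all buffers have $O(\log m)$ bits.

\paragraph{Accuracy.}
Expand the edges of $G_i$ into walks in $G_0$ by taking traces repeatedly. An edge $e$ of $G_0$ occurs at most $\gamma^i$ times in these walks. An edge whose walk contains $e$ has length at least $\vl_e$, so its buffer is at most $\theta/\vl_e$ in absolute value. Thus
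\[
\vl_e|\vx_e-\widetilde{\vx}_e|\le d\gamma^d\theta .
\]
Once $\Update(e)$ has deleted $e$, no such walk contains it, so $\widetilde{\vx}_e=\vx_e$. This remains true when $e$ is reinserted, because newly created edges have empty buffers.

\paragraph{Running time.}
Consider the potential $\sum_ii\sum_{e\in E(G_i)}\vl_e|y_e|$. The flow sent by a step raises it by at most $d\theta$. A trace is no longer than its edge, so flushing $e$ lowers the potential by at least $\vl_e|y_e|$. Hence there are at most $d$ overflows per step in total. Every other flush is charged to the removal of its edge. Each flush and each step, apart from the overflows it causes, takes time $K^{O(1)}$.

By Lemma~\ref{lem:time}, all requirements of Definition~\ref{def:ds} hold for a power of two $\alpha=K^{O(1)}(3\lambda\gamma)^d$. As $\gamma=b^{O(b)}$, $d=O(b^2)$ and $K=2^{O(b^3)}$, this is $b^{O(b^3)}$.
\end{proof}

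\section{Spanner and Embedding}\label{sec:spanner}

It remains to prove Lemma~\ref{lem:spanner}. We cover $J$ by shallow trees, contract their blocks, and split the resulting dense graph into sparse graphs on which we recurse. To control congestion, we stop routing through a block once it has been visited too often.

\begin{proof}[Proof of Lemma~\ref{lem:spanner}]
Let $D=k^3$ and $s=2^{b^3}$. Define $L_0=1$ and $K_0=D$, and for $j\ge1$,
\[
L_j=10\lambda L_{j-1},\qquad\tau_j=sD^2L_{j-1},\qquad K_j=\lambda(D+1)(sD+\tau_j+K_{j-1}).
\]
We show by induction on $j$ that the size, length and visit bounds hold with $L_j$ and $K_j$ whenever $N\le(s/4\lambda)^j$. Since $s/4\lambda\ge\sqrt s$, the value $j=2b+1$ covers all $N\le4m$. It gives $L_j=b^{O(b)}$ and $K_j=2^{O(b^3)}$, as required. For $j=0$, all edges are loops and receive walks with no edges.

\paragraph{Contracting.}
Let $j\ge1$. Apply Lemma~\ref{lem:cover} to $J$ with unit lengths and $r=1$. Put all tree edges into $E'$, and cut the tours into blocks of size $s$. Assign each edge of $J$ to a tree that contains both its endpoints, and view it as joining the blocks of that tree of which they are members. Each block receives at most $sD$ edge ends.

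We first give each edge a walk in this graph of blocks. An edge with both ends in one block gets the walk with no edges. All other edges join blocks of heavy trees, and there are at most $N'=4\lambda N/s$ such blocks. Greedily color these edges with $2sD$ colors, so that edges of one color form a matching. Then bundle the colors into $2s$ groups, each of maximum degree at most $D$.

\paragraph{Recursing.}
Process the groups one at a time. Call a block \emph{full} if the walks returned by earlier recursive calls visit it at least $\tau_j$ times. Each edge of the current group that has a full endpoint is put into $E'$ and serves as its own walk. Recurse on the other edges of the group, which form a graph with at most $N'\le(s/4\lambda)^{j-1}$ vertices. Add the edges kept by the recursive call to $E'$.

A full block is not visited by later recursive calls. So each block is visited at most $\tau_j+K_{j-1}$ times by recursive walks, and at most $sD$ times by the other walks.

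There are at most $ND/2$ recursive walks, each making at most $2L_{j-1}$ visits. So at most $NDL_{j-1}/\tau_j=N/(sD)$ blocks become full, and at most $N$ edges have a full endpoint. Counting the tree edges and the $2s$ recursive calls as well,
\[
|E'|\le\lambda N+N+2s\,L_{j-1}N'\le L_jN .
\]

\paragraph{Lifting.}
We turn each walk on blocks into a walk in $J$. Each visit to a block arrives at one member and leaves from one member, where the first visit starts and the last visit ends at an endpoint of the edge being routed. Replace the visit by the tree path between these two members. This path stays inside the block and has at most $\lambda$ edges. So the lifted walk lies in $E'$ and has at most $L_{j-1}+\lambda(L_{j-1}+1)\le L_j$ edges. A vertex occurs in at most $\lambda(D+1)$ blocks, and is visited at most once for each visit to one of them. So it is visited at most $K_j$ times.

\paragraph{Running time.}
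Each call ignores isolated vertices and empty groups. It spends time $2^{O(b^3)}$ per edge on the cover, the coloring and the lifting. Each edge is passed to at most one recursive call, and the recursion has depth $O(b)$. The total time is $2^{O(b^3)}|E(J)|$.
\end{proof}

\appendix

\section{Proof of the Cover Lemma}\label{app:cover}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Call a vertex \emph{served} once some tree contains its ball of radius $r$. We work in rounds. Each round produces vertex-disjoint trees and serves at least half of the unserved vertices, so $\log N+1\le\lambda$ rounds suffice.

A round starts with a fresh copy $J$ of the graph and the set $W$ of unserved vertices. It keeps the invariant that the original $r$-ball of every vertex of $W$ lies in $J$. While $W$ is nonempty, pick $v\in W$ and let $B_a$ denote the ball of radius $a$ around $v$ in $J$. Find the least $a\in\{0,2r,4r,\dots\}$ with
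\[
|B_{a+2r}|\le2|B_a|\qquad\text{and}\qquad|B_{a+2r}\cap W|\le2|B_a\cap W| .
\]
Each failure more than doubles $|B_a|\cdot|B_a\cap W|$, so $a\le4r\log N$. Output a shortest-path tree of $B_{a+r}$, whose diameter is at most $\lambda r$. Delete $B_{a+r}$ from $J$, and remove $B_{a+2r}$ from $W$.

By the invariant, this tree serves $B_a\cap W$, which is at least half of what we removed from $W$. The invariant persists, because a vertex of $W$ whose $r$-ball meets $B_{a+r}$ lies in $B_{a+2r}$. Dijkstra's algorithm explores only the edges incident to $B_{a+2r}$, and we charge this work to the deleted vertices of $B_a$.
\end{proof}

\section{Capacity and Cost Scaling}\label{app:scaling}

\begin{lemma}\label{lem:scaling}
Minimum-cost flow reduces deterministically to $O(\log(mU)\log(mC))$ instances with $O(m)$ edges and integral data bounded by $m^{O(1)}$, with $O(m)$ additional time per instance.
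\end{lemma}

Since $\log(mU)\log(mC)=O(\log^2m\,\log U\log C)$, this completes the proof of Theorem~\ref{thm:main}.

\begin{proof}
All flows in this proof are integral.

\paragraph{Circulations.}
Subtract $\vu^-$ from the flow, so that the lower capacities are zero, and call the resulting demands $\vd'$. Add a vertex $z$. For each $v$ with $\vd'_v>0$ add an edge $(z,v)$, and for each $v$ with $\vd'_v<0$ add an edge $(v,z)$. Give these edges capacity $|\vd'_v|$ and cost $-mC$.

If the instance is feasible, some circulation saturates all added edges. Then so does every minimum-cost circulation, since otherwise the difference of the two has a conformal cycle through $z$, and this cycle has negative cost. So it suffices to find a minimum-cost circulation with $\bm0\le\vf\le\vu$, where the capacities are $O(mU)$ and the costs are $O(mC)$ in absolute value. Let $n$ and $m$ now refer to this graph.

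\paragraph{Capacities.}
Suppose first that the costs are bounded by $m^{O(1)}$. If $\vu=\bm0$ we are done. Otherwise let $\vu'=\lfloor\vu/2\rfloor$, and recursively find an optimum $\vf$ for $\vu'$. Then $2\vf$ is optimal for $2\vu'$. Let $\vf'$ be an optimum for $\vu$ that is nearest to $2\vf$ in $\ell_1$, and write $\vf'-2\vf$ as a sum of conformal cycles.

Each of these cycles has negative cost, since otherwise we could remove it from $\vf'$. So adding it to $2\vf$ must exceed $2\vu'$ on some edge $e$. That edge has $\vf'_e-2\vf_e=1$, and so lies on no other cycle of the sum. Hence there are at most $m$ cycles, and $\|\vf'-2\vf\|_\infty\le m$. We find an optimal correction to $2\vf$ by solving one instance whose capacities are truncated to $[-m,m]$. In total this takes $O(\log(mU))$ instances.

\paragraph{Costs.}
For general costs we compute an optimum together with integral potentials $\pi$ that certify it. This means that every residual arc $(v,w)$ has nonnegative reduced cost $\vc_{(v,w)}+\pi_v-\pi_w$. If $\vc=\bm0$, this is trivial. Otherwise recursively find $\vf$ and $\pi$ for the costs $\vc/2$ rounded toward zero. Let $\widehat{\vc}$ be $\vc$ reduced by the potentials $2\pi$. Every residual arc of $\vf$ has $\widehat{\vc}$-cost at least $-1$.

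Truncate $\widehat{\vc}$ to $[-n,n]$, call the result $\widetilde{\vc}$, and find an optimum $\vf'$ for $\widetilde{\vc}$ by the previous paragraph. A residual cycle of $\vf$ through a truncated edge has $\widetilde{\vc}$-cost at least $n-(n-1)>0$. So no conformal cycle of $\vf'-\vf$ uses such an edge, and $\vf'$ agrees with $\vf$ on the truncated edges. It follows that $\widehat{\vc}\ge\widetilde{\vc}$ on all residual arcs of $\vf'$. Thus, if $\pi'$ certifies $\vf'$ for $\widetilde{\vc}$, then $2\pi+\pi'$ certifies it for $\vc$.

To find $\pi'$, add to the residual graph of $\vf'$ a root with an arc of cost zero to every vertex. This graph has no negative cycle under $\widetilde{\vc}$, so the distances from the root can serve as $\pi'$. Solve one more instance, which sends one unit from the root to every vertex with all capacities equal to $n$. Routing along a shortest-path tree is feasible, so an optimal flow uses only arcs that are tight for the distances. Its support reaches every vertex, and a search of the support gives $\pi'$. The recursion on costs has depth $O(\log(mC))$.
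\end{proof}

\end{document}
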